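# Talagrand's convolution inequality beyond product spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Talagrand's convolution inequality says that heat flow improves Markov's inequality at level $\eta$ by a factor $\sqrt{\log\eta}$, uniformly in the dimension. It is known for the Ornstein–Uhlenbeck semigroup and for tensor powers of finite chains. We determine when it holds for interacting systems. For diffusions whose potential has bounded Hessian, and for Glauber dynamics with summable interactions, it is equivalent to a defective logarithmic Sobolev inequality, with comparable constants. In the same classes, some improvement of Markov's inequality holds exactly when small sets expand. We also show that Bakry–Émery curvature alone, and hence hypercontractivity alone, gives no improvement that grows with $\eta$.

## 1. Introduction

Let $P_t=e^{tL}$ be a symmetric Markov semigroup on a probability space $(\Omega,\mu)$, with Dirichlet form $\mathcal E(F,G)=-\mu(FLG)$. Put
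$$\Psi_t(\eta)=\sup\{\eta\,\mu(P_tf>\eta):\ f\ge0,\ \mu(f)=1\}.$$
Markov's inequality gives $\Psi_t\le1$, and $\Psi_t$ is nonincreasing in $t$. Talagrand [14] conjectured that $\Psi_t(\eta)\le C_t/\sqrt{\log\eta}$ on the discrete cube, with $C_t$ independent of the dimension.

### Previous results

- **Gaussian space.** After work of Ball, Barthe, Bednorz, Oleszkiewicz and Wolff [3], the Ornstein–Uhlenbeck case was settled by Eldan and Lee [7] and Lehec [10].
- **The cube.** Chen [6] proved the conjecture up to a power of $\log\log\eta$; see also Xiang and Zhang [15]. Lu, Guo and Fang [11] proved it in full. Shaposhnikov [13] gave a martingale proof with $C_t=O(t^{-1/2})$ for small $t$.
- **Other products.** Marsh [12] extended the result to tensor powers of a finite irreducible chain.
- **Other diffusions.** Gozlan, Li, Madiman, Roberto and Samson [8] asked how general the phenomenon is. They treated $L=\Delta-\nabla V\cdot\nabla$ in dimension one, for $0<c\le V''\le C$ under further conditions involving four derivatives of $V$. They list higher dimensions as unknown, and note that even $V=x^2/2+\cos x$ escapes their method.
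- **Without hypercontractivity.** Baraniewicz and Kaleta [4] obtained rates for ground-state transforms of non-local Schrödinger operators, with dimension-dependent constants.

To our knowledge, all previous dimension-free results concern product semigroups.

### The two classes

Fix $K\ge2$. Throughout, $C$ denotes constants that depend **only on $K$**.

**(D) Diffusions.** There are two cases:

- $\Omega=\mathbb R^n$, the $\nabla_v$ are the partial derivatives, and $V\in C^2$.
- $\Omega=G/H$, where $G$ is a compact connected Lie group with a bi-invariant metric. The $\nabla_v$ are the vector fields induced by an orthonormal basis of the Lie algebra, and $V$ is smooth.

In both cases $\mu=e^{-V}dx$ is a probability measure and $L=\sum_v(\nabla_v^2-(\nabla_vV)\nabla_v)$. We assume that the matrix $(\nabla_w\nabla_vV(x))$ has operator norm at most $K$ for every $x$.

**(S) Spin systems.** Here $\Omega=\mathbb Z_q^n$ with $q\le K$. The index $v$ runs over vectors with exactly one nonzero coordinate, and $\nabla_vF(x)=F(x+v)-F(x)$. The generator $L=\sum_vc_v\nabla_v$ is reversible for $\mu$. We assume that $1/K\le c_v(x)\le K$, and that the matrix $J_{vw}=\|\nabla_vc_w\|_\infty$ has row and column sums at most $K$.

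Class (S) contains the heat-bath and Metropolis dynamics of Ising and Potts models with bounded fields and uniformly summable couplings, at any temperature. Neither class involves a convexity or smallness assumption. The Lévy generators of [4] are not covered.

### Results

For $\eta>1$, measure the noise stability of sets of size $1/\eta$ by
$$\sigma(\eta)=\sup\{\eta^{-1}\|P_1h\|_{L^2(\mu)}^2:\ 0\le h\le\eta,\ \mu(h)\le1\}\in[1/\eta,1].$$

**Theorem 1.** *In classes (D) and (S), for $0<t\le1$ and $\eta>1$,*
$$\Psi_t(\eta)\le\frac{C}{\sqrt{t\,\log(1/\sigma(\eta))}}.$$

Let $\Lambda,\Theta\in[1,\infty]$ be the least constants such that
$$\operatorname{Ent}_\mu(g^2)\le\Lambda\big(\mathcal E(g,g)+\mu(g^2)\big),\qquad \Psi_t(\eta)\le\sqrt{\frac{\Theta}{t\log\eta}}$$
for all $g$, all $0<t\le1$ and all $\eta>1$. The first inequality is the defective log-Sobolev inequality. Together with a spectral gap, it is equivalent to hypercontractivity [2, Chapter 5].

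**Theorem 2.** *In classes (D) and (S):*

*(a) $C^{-1}\Lambda\le\Theta\le C\Lambda$.*

*(b) $\Psi_t(\eta)\to0$ as $\eta\to\infty$ for every $t>0$ if and only if $\sigma(\eta)\to0$. The same holds for uniform convergence over any family with a common $K$.*

The upper bound on the Hessian cannot be dropped.

**Theorem 3.** *There are a smooth $V:\mathbb R\to\mathbb R$ with $V''\ge1$ and a constant $c_0>0$ such that the hypercontractive semigroup generated by $\partial_x^2-V'\partial_x$ satisfies $\limsup_{\eta\to\infty}\Psi_t(\eta)\ge c_0$ for every $t>0$.*

Here are some consequences, all uniform in the dimension.

1. If $\alpha I\le\nabla^2V\le\beta I$ on $\mathbb R^n$ with $\alpha>0$, then for all $t>0$, $\eta>1$ and densities $f$,
$$\mu(P_tf>\eta)\le\frac{C_0}{\eta}\sqrt{\frac{\max(\beta,1/t)}{\alpha\log\eta}}$$
with $C_0$ universal. To see this, rescale to $\beta=1$ and use the Bakry–Émery criterion. This settles the higher-dimensional diffusion problem listed in [8].
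2. Talagrand's inequality holds for $V=\sum_i(x_i^2/2+\cos x_i)$, by bounded perturbation and tensorization of the log-Sobolev inequality.
3. It holds with a universal constant for the heat semigroup on every $G/H$ as above with $\mathrm{Ric}\ge1$. This includes suitably scaled spheres and compact simple Lie groups.
4. It holds for the Glauber dynamics of the zero-field Ising ferromagnet in boxes of $\mathbb Z^d$ with free boundary, uniformly in the box, at every temperature above the critical one. The log-Sobolev inequality there is due to Bauerschmidt and Dagallier [5].
5. For $V=\sum_i(1+x_i^2)^{p/2}$ with $1<p<2$, hypercontractivity fails. Still, $\Psi_t(\eta)\le C_p\,t^{-1/2}(\log\eta)^{-(1-1/p)}$ for $t\le1$ (see Section 5).

### Method

We estimate the flux of one vector field through the level set $\{P_tf=\eta\}$ in two ways. This scheme, and the sign observation in Step 3 of Section 4, appear in [13]. Building the field from later times of the flow goes back to [7, 6].

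Those proofs rely on explicit bridges, independence, or a lower bound on $\nabla^2\log P_tf$. We replace these inputs by two dimension-free $L^2$ estimates for the law of the process at time $t$, Propositions 7 and 8. Both come from almost orthogonality between time scales, and they use only first derivatives of the drift or the rates.

## 2. Gradient estimates along the flow

**Regularity.** Fix a density $f$. In case (D) we assume $f\in C_b^\infty$. On $\mathbb R^n$ we also assume that $V$ is smooth with bounded derivatives of all orders $\ge2$. Then $P_s$ preserves $C_b^\infty$, with bounds locally uniform in $s$, and $\nabla V\in L^2(\mu)$. This justifies the calculations below.

These assumptions lose no generality in Theorem 1. Convolving $V$ with an even mollifier preserves the Hessian bound and approximates $V$ and $\nabla V$ uniformly. By Girsanov's theorem the semigroups then converge in the $L^\infty$ operator norm, so the inequality passes to the limit. General $f$ follows by $L^1$ approximation and Fatou's lemma.

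**Notation.** Let $X_r$ be the process started from $f\mu$. Its law is $\nu_r=u_r\mu$, where $u_r=P_rf$. For array-valued functions put
$$\langle A,B\rangle_r=\int A\cdot B\,d\nu_r,\qquad\|A\|_r^2=\langle A,A\rangle_r .$$
The subscript is a *time*, and the dot is the entrywise scalar product. The operators $P_s$ and $L$ act entrywise, and $\nabla F=(\nabla_vF)_v$ adds one index.

In case (D) set $c_v=2$. Let $c$ denote multiplication by $c_v$ in the most recently added index. In both classes,
$$L(A\cdot B)-A\cdot LB-B\cdot LA=c\nabla A\cdot\nabla B .$$
Let $R=\nabla L-L\nabla$. For $0\le s\le T$,
$$\|P_sF\|_{T-s}\le\|F\|_T,\tag{1}$$
$$\langle A,B\rangle_T=\langle P_sA,P_sB\rangle_{T-s}+\int_0^s\langle c\nabla P_rA,\nabla P_rB\rangle_{T-r}\,dr,\tag{2}$$
$$\nabla P_sF=P_s\nabla F+\int_0^sP_{s-r}RP_rF\,dr.\tag{3}$$
Here (1) is Jensen's inequality. Identities (2) and (3) follow by differentiating $\langle P_rA,P_rB\rangle_{T-r}$ and $P_{s-r}\nabla P_rF$ in $r$.

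**Lemma 4.** *In case (S), for $0<r\le2$ and all $x,v$, we have $\nu_r(x)\le(C/r)\,\nu_r(x+v)$. Consequently $|\nabla_v\log u_r|\le C\log(4/r)$.*

*Proof.* By linearity we may start the process at a point $y$. Let $\omega_i$ record the jumps at site $i$ during $[0,r]$, and let $N_i$ be their number. Let $\bigotimes_i\pi_i$ be the law of $\omega$ when all rates equal $1$. The true law has density $\exp\sum_lH_l$, where
$$H_l=\sum_{(s,w)\in\omega_l}\log c_w(X_{s-})+\sum_{w\text{ at }l}\int_0^r(1-c_w(X_s))\,ds .$$
Let $j_{il}$ be the sum of $J_{vw}$ over $v$ at site $i$ and $w$ at site $l$, so that $\sum_lj_{il}\le K^2$. We have $|H_i|\le C(N_i+1)$. Changing $\omega_i$ changes $\sum_{l\ne i}H_l$ by at most
$$G_i=\sum_{l\neq i}j_{il}(KN_l+2).$$
So, given the other records $\omega_{-i}$, the law of $\omega_i$ is proportional to $\varrho\,\pi_i$ for a function $\varrho$ with
$$e^{-C(N_i+1)}\le\varrho\le e^{C(N_i+1)+G_i}.$$

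Let $A_b$ be the event that the final spin at $i$ is $b$. Put $r_b=1$ if $b=y_i$, and $r_b=r$ otherwise. Records with at most one jump give $\int_{A_b}\varrho\,d\pi_i\ge r_b/C$. Under $\pi_i$ the variable $N_i$ is Poisson with mean $(q-1)r$, and $N_i\ge1$ on $A_b$ if $b\ne y_i$. Hence $\int_{A_b}e^{\lambda N_i}\varrho\,d\pi_i\le C_\lambda r_be^{G_i}$ for $\lambda\ge0$. It follows that
$$\mathbb P(A_b\mid\omega_{-i})\ge re^{-G_i}/C,\qquad \mathbb E[e^{\lambda N_i}\mid\omega_{-i},A_b]\le C_\lambda e^{G_i}.\tag{4}$$

Put $N^*=\max_i\mathbb E[N_i\mid X_r=x]$, which is finite. Apply Jensen's inequality to the second bound in (4) with $b=x_i$, and average given $X_r=x$. This gives
$$\lambda N^*\le\log C_\lambda+K^3N^*+2K^2 .$$
Taking $\lambda=2K^3$ shows that $N^*\le C$, and so $\mathbb E[G_i\mid X_r=x]\le C$. For $v$ at site $i$, the first bound in (4) and Jensen's inequality give
$$\mathbb P(X_r=x+v)\ge\frac rC\,\mathbb E\big[\mathbf 1_{\{X_r=x\}}e^{-G_i}\big]\ge\frac r{C'}\,\mathbb P(X_r=x).$$
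The last assertion follows because reversibility gives $\mu(x+v)/\mu(x)\in[K^{-2},K^2]$. ∎

**Lemma 5.** *In both classes, for $0<r\le2$,*
$$\|RF\|_r\le Cr^{-1/2}\|\nabla F\|_r,\qquad |cP_rM-P_r(cM)|^2\le Cr\,P_r|M|^2 .$$

*Proof.* In case (D) the second bound is trivial. Each $\nabla_v$ is a derivation that commutes with $\sum_w\nabla_w^2$; on $G/H$ this sum is the Casimir operator. Therefore
$$\nabla_v(\nabla V\cdot\nabla F)=\nabla\nabla_vV\cdot\nabla F+\nabla V\cdot\nabla\nabla_vF .$$
Thus $(RF)_v=-\nabla\nabla_vV\cdot\nabla F$ and $|RF|\le K|\nabla F|$.

In case (S), direct calculation gives $(RF)_v(x)=\sum_w\nabla_vc_w(x)\,\nabla_wF(x+v)$. By Cauchy–Schwarz,
$$|(RF)_v(x)|^2\le K\sum_wJ_{vw}|\nabla_wF(x+v)|^2 .$$
Integrate against $\nu_r$, use Lemma 4, and sum over $v$. This proves the first bound.

Next, $\mathbb E_x|c_v(X_r)-c_v(x)|\le rK\sum_wJ_{wv}$, so $\mathbb E_x|c_v(X_r)-c_v(x)|^2\le K^3r$. The second bound follows by Cauchy–Schwarz in each entry. ∎

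**Lemma 6.** *For $0<s\le T\le2$:*

*(i)* $\|\nabla P_sF\|_{T-s}\le C\|\nabla F\|_T$.

*(ii)* $\int_0^T\big(\|\nabla P_rF\|_{T-r}^2+\|P_r\nabla F\|_{T-r}^2\big)\,dr\le C\|F\|_T^2$.

*(iii)* $\|\nabla P_sF\|_{T-s}+\|P_s\nabla F\|_{T-s}\le Cs^{-1/2}\|F\|_T$.

*(iv)* $\|\nabla\nabla P_sF\|_{T-s}\le Cs^{-1}\|F\|_T$ *if $s\le T/2$.*

*Proof.* Let $\alpha(r)=\|\nabla P_rF\|_{T-r}$. By (1), (3) and Lemma 5,
$$\alpha(s)\le\alpha(0)+C\int_0^s(T-r)^{-1/2}\alpha(r)\,dr .$$
Gronwall's lemma gives (i).

Applying (i) to $P_rF$ gives $\alpha(s)\le C\alpha(r)$ for $r\le s$. By (2), $\int_0^T\alpha^2\le K\|F\|_T^2$. Hence $\alpha(s)\le Cs^{-1/2}\|F\|_T$. Using (3) again,
$$\|P_s\nabla F\|_{T-s}\le\alpha(s)+C\|F\|_T\int_0^T\frac{dr}{\sqrt{r(T-r)}}=\alpha(s)+C\pi\|F\|_T .$$
This proves (ii) and (iii).

For (iv), put $G=P_{s/2}F$. Write (3) for $\nabla P_{s/2}G$ and apply $\nabla$. By (iii), Lemma 5 and (i),
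$$\|\nabla\nabla P_{s/2}G\|_{T-s}\le C\Big(s^{-1/2}+(T-s)^{-1/2}\int_0^{s/2}\frac{dr}{\sqrt{s/2-r}}\Big)\|\nabla G\|_{T-s/2}.$$
Since $T-s\ge s$, the bracket is at most $Cs^{-1/2}$. Now bound $\|\nabla G\|_{T-s/2}$ by (iii). ∎

## 3. Two estimates for the law at time $t$

From now on $0<t\le1$. The first estimate is an analogue, for $\nu_t$, of the $L^2$ bound for the Gaussian divergence operator.

**Proposition 7.** *For every field $a=(a_v)$ and scalar function $g$,*
$$|\langle a,\nabla g\rangle_t|\le C\|g\|_t\big(t^{-1/2}\|a\|_t+\|\nabla a\|_t\big).$$

*Proof.* Put $\tau=t/4$, $F_r=P_r\nabla g$ and $M=c\nabla a$. For $0\le r\le t$ define
$$\gamma(r)=\|F_r\|_{t-r},\qquad\alpha(r)=\|\nabla P_rM\|_{t-r},$$
and extend both by zero for $r>t$. By Lemma 6(ii),
$$\|\gamma\|_{L^2(dr)}\le C\|g\|_t,\qquad\|\alpha\|_{L^2(dr)}\le C\|\nabla a\|_t .$$
By (1), $\gamma$ is nonincreasing. Lemma 6(iii) applied to $F_{r/2}$ gives
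$$\|\nabla F_r\|_{t-r}\le Cr^{-1/2}\gamma(r/2).\tag{5}$$

By (2),
$$\langle a,\nabla g\rangle_t=\langle P_\tau a,F_\tau\rangle_{t-\tau}+\int_0^\tau\langle c\nabla P_ra,\nabla F_r\rangle_{t-r}\,dr .$$
The first term is at most $Ct^{-1/2}\|a\|_t\|g\|_t$ in absolute value, by Lemma 6(iii). For $r\le\tau$, formula (3), Lemma 5 and Lemma 6(i) give
$$\|c\nabla P_ra-P_rM\|_{t-r}\le C(rt^{-1/2}+r^{1/2})\|\nabla a\|_t\le Cr^{1/2}\|\nabla a\|_t .$$
By (5), replacing $c\nabla P_ra$ by $P_rM$ in the integral therefore costs at most $C\|\nabla a\|_t\|g\|_t$.

Now apply (2) a second time:
$$\langle P_rM,\nabla F_r\rangle_{t-r}=\langle P_{r+\tau}M,P_\tau\nabla F_r\rangle_{t-r-\tau}+\int_0^\tau\langle c\nabla P_{r+s}M,\nabla P_s\nabla F_r\rangle_{t-r-s}\,ds .$$
The first term on the right is bounded by $C\|\nabla a\|_t\,\tau^{-1/2}\gamma(r)$. Its integral over $r\in[0,\tau]$ is bounded by $C\|\nabla a\|_t\|g\|_t$.

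For the second term, Lemma 6(iii) gives
$$\|\nabla P_s\nabla F_r\|_{t-r-s}\le Cs^{-1/2}\|P_{s/2}\nabla F_r\|_{t-r-s/2}\le Cs^{-1/2}\min(s^{-1/2},r^{-1/2})\,\gamma(r/2).$$
The two entries of the minimum come from Lemma 6(iii) and from (1) with (5), respectively. Substituting $s=\lambda r$ bounds the remaining double integral by
$$C\int_0^\infty\min(\lambda^{-1},\lambda^{-1/2})\int_0^\infty\alpha((1+\lambda)r)\,\gamma(r/2)\,dr\,d\lambda .$$
By Cauchy–Schwarz in $r$, this is at most
$$C\|\alpha\|_{L^2(dr)}\|\gamma\|_{L^2(dr)}\int_0^\infty\frac{\min(\lambda^{-1},\lambda^{-1/2})}{\sqrt{1+\lambda}}\,d\lambda\le C\|\nabla a\|_t\|g\|_t .\qquad∎$$

**Proposition 8.** *Let $\phi=\int_0^1P_s\psi_s\,ds$, where $(\psi_s)$ is a smooth family of scalar functions, and let $B(s)=\|\nabla\psi_s\|_{t+s}$. Then*
$$t^{-1/2}\|\nabla\phi\|_t+\|\nabla\nabla\phi\|_t\le C\Big(\int_0^tB^2\Big)^{1/2}+Ct^{-1/2}\int_0^1B .$$

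*Proof.* By (3) and Fubini's theorem,
$$\nabla\phi=\int_0^1P_r\theta_r\,dr,\qquad\theta_r=\nabla\psi_r+\int_r^1RP_{s-r}\psi_s\,ds .$$
Put $b(r)=\|\theta_r\|_{t+r}$ and $\bar B=\int_0^1B$. By Lemmas 5 and 6(i), $b(r)\le B(r)+C(t+r)^{-1/2}\bar B$. Hence
$$\int_0^1b\le C\bar B,\qquad\int_0^tb^2\le2\int_0^tB^2+C\bar B^2 .$$
By (1), $\|\nabla\phi\|_t\le C\bar B$. By Lemma 6(iii), $\|\int_t^1\nabla P_r\theta_r\,dr\|_t\le Ct^{-1/2}\bar B$. It remains to prove
$$\Big\|\int_0^t\nabla P_r\theta_r\,dr\Big\|_t^2\le C\int_0^tb^2.\tag{6}$$

For $0<\delta\le t$, identity (2) and Lemma 6(i), (iii) give
$$|\langle M,\nabla F\rangle_t|\le C\delta^{-1/2}\|M\|_t\|F\|_t+C\delta^{1/2}\|\nabla M\|_t\|\nabla F\|_t .$$
Let $0<r\le s\le t$, and take $M=\nabla P_s\theta_s$ and $F=P_r\theta_r$. By (1) and Lemma 6(iii), (iv),
$$\|F\|_t\le b(r),\quad\|\nabla F\|_t\le\frac{Cb(r)}{\sqrt r},\quad\|M\|_t\le\frac{Cb(s)}{\sqrt s},\quad\|\nabla M\|_t\le\frac{Cb(s)}{s}.$$
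Choosing $\delta=\sqrt{rs}$ gives
$$|\langle\nabla P_s\theta_s,\nabla P_r\theta_r\rangle_t|\le Cr^{-1/4}s^{-3/4}\,b(r)b(s).$$
Expand the square in (6) and substitute $r=\lambda s$. The left side of (6) is at most
$$C\int_0^1\lambda^{-1/4}\int_0^tb(\lambda s)b(s)\,ds\,d\lambda\le C\int_0^1\lambda^{-3/4}d\lambda\int_0^tb^2 .\qquad∎$$

## 4. Proof of Theorem 1

Put $m=\frac12\log(1/\sigma(\eta))$. Since $\Psi_t\le1$, we may assume $m\ge3$. For $z\ge0$ define
$$\psi(z)=\log\frac{\eta+e^mz}{\eta+z},\qquad\text{so that}\qquad\psi'(z)=\frac1{z+\eta e^{-m}}-\frac1{z+\eta}.$$
This function is increasing and concave, and it satisfies
$$0\le\psi\le m,\qquad z\psi'(z)\le1,\qquad\psi(z)\le e^m\sqrt{z/\eta},\qquad\psi(z)\ge m-\log3\ \text{ for }z\ge\eta/2 .$$
Set
$$\psi_s=\psi(u_{t+s}),\qquad\phi=\int_0^1P_s\psi_s\,ds .$$

**Step 1: the size of $\phi$.** Let $D(s)=\mathcal E(u_{t+s},\psi_s)\ge0$ and $\Phi(z)=\int_0^z\psi\in[0,mz]$. Then $D(s)=-\frac d{ds}\mu(\Phi(u_{t+s}))$, so $\int_0^1D\le m$. We claim that
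$$\|\nabla\psi_s\|_{t+s}^2\le C\log\frac4{t+s}\;D(s).\tag{7}$$
Write $u=u_{t+s}$. In case (D), the claim follows from $u\psi'(u)^2\le\psi'(u)$.

In case (S), use $z\psi'(z)\le1$ and the elementary inequality $|\log\rho|\le(1+|\log\rho|)|\rho-1|$. They give
$$u|\nabla_v\psi(u)|\le u|\nabla_v\log u|\le(1+|\nabla_v\log u|)\,|\nabla_vu| .$$
Multiply by $|\nabla_v\psi(u)|$ and note that $\nabla_vu$ and $\nabla_v\psi(u)$ have the same sign. Lemma 4 then gives (7).

With $B$ as in Proposition 8, inequality (7) gives $\int_0^tB^2\le Cm\log(4/t)$. By Cauchy–Schwarz it also gives $\int_0^1B\le C\sqrt m$. Thus
$$t^{-1/2}\|\nabla\phi\|_t+\|\nabla\nabla\phi\|_t\le C\sqrt{m/t}.\tag{8}$$

**Step 2: a lower bound for the flux.** Suppose that $0\le h\le\eta$, $\mu(h)\le1$, and $h=0$ where $u_t<\eta/2$. Concavity gives $\psi'(u)Lu\ge L\psi(u)$, that is, $\partial_s\psi_s\ge L\psi_s$. Therefore
$$\frac d{ds}\,\mu(\psi_sP_sh)\ge-2\mathcal E(P_sh,\psi_s)=-2\mathcal E(h,P_s\psi_s).$$
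At $s=0$ we have $\mu(\psi_0h)\ge(m-\log3)\mu(h)$. At $s=1$, the definition of $m$ gives
$$\mu(\psi_1P_1h)\le\|\psi_1\|_{L^2(\mu)}\|P_1h\|_{L^2(\mu)}\le e^m\eta^{-1/2}\cdot\eta^{1/2}e^{-m}=1 .$$
Integrating over $s\in[0,1]$, we obtain
$$2\mathcal E(h,\phi)\ge(m-\log3)\,\mu(h)-1.\tag{9}$$

**Step 3: an upper bound for the flux.** Let $E=\{u_t>\eta\}$. We choose $h$ as in Step 2 with $h\ge\eta/2$ on $E$, a function $0\le g\le1$, and a field $a$, such that
$$\mathcal E(h,\phi)\le\langle a,\nabla g\rangle_t,\qquad|a|\le C|\nabla\phi|,\qquad|\nabla a|\le C(|\nabla\phi|+|\nabla\nabla\phi|).\tag{10}$$

In case (D), take a smooth nondecreasing $\chi$ equal to $0$ on $[0,\eta/2]$ and to $1$ on $[\eta,\infty)$. Put
$$g=\chi(u_t),\qquad h=\int_0^{u_t}z\chi'(z)\,dz,\qquad a=\nabla\phi .$$
Then $h\le\min(u_t,\eta)$ and $\nabla h=u_t\nabla g$, so (10) holds.

In case (S), put
$$g=\mathbf 1_E,\qquad h=\eta\mathbf 1_E,\qquad a_v=c_v\min(\nabla_v\phi,0).$$
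By reversibility we may count each edge once, in the direction in which $\phi$ decreases. This gives $\mathcal E(h,\phi)=\eta\,\mu(a\cdot\nabla g)$. By the definition of $E$, we have $(u_t-\eta)\nabla_vg\le0$ everywhere. Since $a_v\le0$, it follows that
$$\eta\,\mu(a\cdot\nabla g)\le\mu(u_t\,a\cdot\nabla g)=\langle a,\nabla g\rangle_t .$$
The bounds on $a$ follow from $c_v\le K$, from $|\nabla c_v|\le K$, and from the fact that $\min(\cdot,0)$ is $1$-Lipschitz.

**Conclusion.** Proposition 7, (8) and (10) give $\mathcal E(h,\phi)\le C\sqrt{m/t}$. By (9),
$$\eta\,\mu(E)\le2\mu(h)\le\frac{2+C\sqrt{m/t}}{m-\log3}\le\frac{C'}{\sqrt{tm}}.\qquad∎$$

## 5. Proof of Theorem 2

In this section $\|\cdot\|$ is the norm of $L^2(\mu)$.

**The bound $\Theta\le C\Lambda$.** Let $h\ne0$ be as in the definition of $\sigma(\eta)$, and put $y(s)=\|P_sh\|^2$. Then $y(0)\le\eta$. Since $\mu(P_sh)\le1$, Jensen's inequality gives $\operatorname{Ent}_\mu((P_sh)^2)\ge y\log y$. As $y'=-2\mathcal E(P_sh,P_sh)$, we obtain
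$$(\log y-\Lambda)'\le-\frac2\Lambda(\log y-\Lambda).$$
Hence, if $\log\eta\ge2\Lambda$,
$$\log\frac1{\sigma(\eta)}\ge(1-e^{-2/\Lambda})(\log\eta-\Lambda)\ge\frac{\log\eta}{4\Lambda},$$
and Theorem 1 applies. If $\log\eta<2\Lambda$, use $\Psi_t\le1$.

**Part (b).** One implication is Theorem 1. For the other, let $0\le h\le1$ and $\mu(h)\le\delta$. Then $h/\delta$ is dominated by a density, so
$$\|P_th\|^2=2\int_0^1\lambda\,\mu(P_th>\lambda)\,d\lambda\le2\delta\int_0^1\Psi_t(\lambda/\delta)\,d\lambda.\tag{11}$$
Thus $\sigma(\eta)\le2\int_0^1\Psi_1(\lambda\eta)\,d\lambda$, and dominated convergence finishes the proof.

**The bound $\Lambda\le C\Theta$.** We use the truncation method of [1]. Put $Q=10^4\Theta$. Let $k\ge0$ be an integer, and suppose that $0\le h\le1$ and $\mu(h)\le\delta\le4^{-k}$. We claim that
$$k\|h\|^2\le2Q\,\mathcal E(h,h)+k\delta/8+Q\delta.\tag{12}$$
This is clear if $k<Q$. Otherwise take $t=Q/k$ and split the integral in (11) at $\lambda=2^{-k}$. This gives
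$$\|P_th\|^2\le2\delta\big(2^{-k}+\sqrt{2\Theta/Q}\big)\le\delta/8 .$$
The spectral theorem gives $\|h\|^2\le2t\,\mathcal E(h,h)+\|P_th\|^2$, and (12) follows.

Let $g$ be bounded with $\|g\|=1$. Put
$$h_k=\min\{(2^{-k}|g|-1)_+,1\},\qquad\delta_k=\mu(|g|>2^k)\le4^{-k}.$$
Then $\mu(h_k)\le\delta_k$, $\|h_k\|^2\ge\delta_{k+1}$, and $\sum_k4^k\mathcal E(h_k,h_k)\le\mathcal E(g,g)$. Set $A_0=\sum_{k\ge0}4^k\delta_k\le4/3$ and $A_1=\sum_{k\ge0}k4^k\delta_k<\infty$. Multiplying (12) by $4^k$ and summing gives
$$\tfrac14(A_1-A_0)\le2Q\,\mathcal E(g,g)+\tfrac18A_1+QA_0 .$$
Therefore
$$\operatorname{Ent}_\mu(g^2)\le4\log4\,(A_0+A_1)\le C\Theta\,(\mathcal E(g,g)+1).$$
Unbounded $g$ follow by truncation. ∎

**Proof of consequence 5.** Put $\kappa=2-2/p$. Latała and Oleszkiewicz [9] proved that the measure proportional to $e^{-|x|^p}dx$ satisfies
$$\mu(g^2)-\mu(|g|^r)^{2/r}\le C_p(2-r)^{\kappa}\,\mathcal E(g,g),\qquad1\le r<2,$$
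and that this inequality tensorizes. It is stable under bounded perturbations of the one-dimensional potential, so it holds for our $\mu$, uniformly in $n$.

We may assume $\eta\ge e$. Take $g=P_sh$ and $y$ as above, and choose $2-r=1/\log\eta$. As long as $y\ge\sqrt\eta$, Hölder's inequality gives
$$\mu(g^r)^{2/r}\le y^{1-(2-r)/r}\le e^{-1/4}y ,$$
and hence $y'\le-c_p(\log\eta)^\kappa y$. Thus $\log(1/\sigma(\eta))\ge c_p'(\log\eta)^\kappa$, and Theorem 1 applies. ∎

## 6. Proof of Theorem 3

The idea is that a very steep slope acts as an accurate clock. It delivers the process to a short interval at a prescribed time.

Let $A_0=4$ and $A_{j+1}=A_j^3$. Choose a smooth nondecreasing function $b$ equal to $A_0$ on $(-\infty,A_0]$ and to $A_{j+1}$ on $[A_j+1/A_j,\,A_{j+1}]$. Let $V'(x)=x+b(x)$, normalized so that $\mu=e^{-V}dx$ is a probability measure. Then $V''\ge1$, so the semigroup is hypercontractive by the Bakry–Émery criterion.

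Fix $t>0$ and let $A=A_j$ with $j$ large. Put $z=A-1/A$. Let $dX=-V'(X)\,ds+\sqrt2\,dW$ start from $y>z$, and let $T$ be its hitting time of $z$.

**The mean of $T$.** For $x\ge z$ define $U$ by
$$U(z)=0,\qquad U'(x)=\int_x^\infty e^{V(x)-V(\xi)}\,d\xi .$$
Then $LU=-1$, and convexity gives $0<U'\le1/V'\le1/A$. For $k>j$ we have $V'\le2A_k$ on $[A_k/2,A_k]$, so $U'\ge e^{-2}/A_k$ on $[A_k/2,A_k-1]$. Hence $U$ increases to $\infty$. Itô's formula gives
$$\mathbb E_yT=U(y),\qquad\operatorname{Var}_yT=2\,\mathbb E_y\int_0^TU'(X_s)^2\,ds .$$

**The variance of $T$.** Let $I=[z,A+1/A]$. Inserting $\mathbf 1_I(\xi)$ in the integral defining $U'$ gives, by the same calculation, the expected time spent in $I$ before $T$. This time is at most $|I|/A=2A^{-2}$. To the right of $I$ we have $U'\le A^{-3}$. So if $U(y)\le t$ and $j$ is large,
$$\operatorname{Var}_yT\le4A^{-4}+2tA^{-6}\le5A^{-4}.$$

Let $f$ be a density supported on the nondegenerate interval where $t-7A^{-2}\le U\le t-5A^{-2}$. Start $X$ from $f\mu$. By Chebyshev's inequality, with probability at least $1/2$,
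$$A^{-2}\le t-T\le11A^{-2}.$$

**The density at time $t$.** On $[z-1/A,z+1/A]$ we have $V'(x)=x+A$. Rescale space around $z$ by $A$ and time by $A^2$. The drift and its derivative are then bounded by $2$ on $[-1,1]$. By Girsanov's theorem, the rescaled Dirichlet heat kernel is comparable to that of Brownian motion, with universal constants, for times in $[1,11]$.

The strong Markov property at $T$ now shows that $X_t$ has Lebesgue density at least $c_1A$ on $I'=[z-\frac1{2A},z+\frac1{2A}]$, where $c_1>0$ is universal. The potential varies by at most $2$ on $I'$, so $e^{-V}\le e^2A\,\mu(I')$ there. Consequently
$$P_tf\ge\frac{c_1e^{-2}}{\mu(I')}\quad\text{on }I'.$$
Put $c_0=c_1e^{-2}/2$ and $\eta_j=c_0/\mu(I')$. Then $\Psi_t(\eta_j)\ge c_0$, and $\eta_j\to\infty$ as $j\to\infty$. ∎

## References

1. D. Bakry, T. Coulhon, M. Ledoux, L. Saloff-Coste, *Sobolev inequalities in disguise*, Indiana Univ. Math. J. 44 (1995).
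2. D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
3. K. Ball, F. Barthe, W. Bednorz, K. Oleszkiewicz, P. Wolff, *$L^1$-smoothing for the Ornstein–Uhlenbeck semigroup*, Mathematika 59 (2013).
4. M. Baraniewicz, K. Kaleta, *Smoothing on $L^1$ for ground state transformed semigroups in non-local settings*, arXiv:2602.17178.
5. R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for near critical Ising models*, Comm. Pure Appl. Math. 77 (2024).
6. Y. Chen, *Talagrand's convolution conjecture up to loglog via perturbed reverse heat*, arXiv:2511.19374.
7. R. Eldan, J. R. Lee, *Regularization under diffusion and anticoncentration of the information content*, Duke Math. J. 167 (2018).
8. N. Gozlan, X.-M. Li, M. Madiman, C. Roberto, P.-M. Samson, *Log-Hessian and deviation bounds for Markov semi-groups, and regularization effect in $L^1$*, Potential Anal. 58 (2023).
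9. R. Latała, K. Oleszkiewicz, *Between Sobolev and Poincaré*, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1745, Springer, 2000.
10. J. Lehec, *Regularization in $L_1$ for the Ornstein–Uhlenbeck semigroup*, Ann. Fac. Sci. Toulouse Math. 25 (2016).
11. J. Lu, S. Guo, E. X. Fang, *Weak-type bounds for convolution on the Boolean hypercube*, arXiv:2608.15515.
12. A. Marsh, *Talagrand's convolution bound for tensor powers of finite-state Markov semigroups*, arXiv:2611.14869.
13. A. Shaposhnikov, *Some remarks on Talagrand's convolution conjecture*, arXiv:2609.11290.
14. M. Talagrand, *A conjecture on convolution operators, and a non-Dunford–Pettis operator on $L^1$*, Israel J. Math. 68 (1989).
15. Y. Xiang, Z. Zhang, *Layerwise terminal discrepancy in Chen's reverse-heat coupling on the Boolean cube*, arXiv:2606.04573.
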